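\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\hreg}{\mathfrak h_{\rm reg}}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newcommand{\sM}{\mathsf M}
\newcommand{\se}{\mathsf e}

\begin{document}
\title{\bf Frobenius manifolds and the Riemann--Hilbert--Birkhoff problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{{\it Keywords}: Semisimple Frobenius manifolds, flat F-manifolds, inverse monodromy problem, Stokes matrices, tau functions}

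\begin{abstract}
We solve the inverse monodromy problem for semisimple Frobenius manifolds and flat F-manifolds. Dubrovin's Riemann--Hilbert problem is solvable at generic canonical coordinates for every admissible set of monodromy data, and flat F-manifolds correspond exactly to the data that satisfy a stability condition. We also find the multiplicities of the divisor where solvability fails, and prove that the Riemann--Hilbert--Birkhoff map from ${\rm so}_n$ to the space of Stokes matrices is always surjective.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Dubrovin \cite{Du1} defined Frobenius manifolds in order to put the WDVV equations of topological field theory in geometric form. They occur in singularity theory, in quantum cohomology and on the orbit spaces of reflection groups, see \cite{Du1, Du2, Sab}. The semisimple ones are of particular importance. By the work of Givental \cite{Giv}, Teleman \cite{Tel} and Dubrovin--Zhang \cite{DZ}, each of them determines a cohomological field theory in all genera and an integrable hierarchy. Forgetting the metric leads to the flat F-manifolds of Getzler \cite{Get} and Manin \cite{Man}, to which Arsie, Buryak, Lorenzoni and Rossi \cite{ABLR} have carried over a part of this theory.

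Both kinds of manifolds are studied through a linear system $dF/dz=(u+V/z)F$, where $u$ is the diagonal matrix of canonical coordinates and $V$ is skew-symmetric in the Frobenius case. Dubrovin proved that the monodromy data of this system determine the Frobenius manifold, and Cotti \cite{Co2} did the same for flat F-manifolds. Taking the Stokes matrix defines the Riemann--Hilbert--Birkhoff map $\nu(u):{\rm so}_n\to U_+$ to the upper triangular unipotent matrices. Ugaglia \cite{Ug} and Boalch \cite{Boa} showed that it is a Poisson map, and Boalch identified the Stokes data of a general $V$ with points of the dual Poisson group ${\rm GL}_n^*$. Xu \cite{Xu} regards $U_+$ and ${\rm GL}_n^*$ as the moduli spaces of Frobenius manifolds and flat F-manifolds, and quantizes this picture by Knizhnik--Zamolodchikov connections.

This classification has been missing its existence half: which monodromy data actually belong to a manifold? To recover the manifold one has to solve a Riemann--Hilbert problem. Dubrovin \cite[Lecture 3]{Du1} solved it for Stokes matrices close to the identity, and noted that the general theory of its solvability is ``far from being completed''. Further results cover rank three \cite{DM, Guz}, Hurwitz spaces \cite{Shr}, Hermitian data \cite{Boa} and generic data \cite{TX}. By the theorem of Malgrange and Miwa \cite{Mal, Miw}, the problem is solvable for all $u$ outside a hypersurface, provided that it is solvable for one $u$. The reconstruction theorems in \cite{Du2, CDG, Co1, Co2} also start from a solution at one point. For general meromorphic connections, Bolibruch's method \cite{Bol, BMM} solves the problem for irreducible data at the price of changing the exponents by integers. With the exponents fixed, Heu \cite{Heu} settled the irreducible case in rank two. Statements of this kind in higher rank and genus were put forward in \cite{BHH}, while Landesman and Litt \cite{LL} found counterexamples among connections with no irregular pole.

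In this paper we answer the existence question in every rank, with no assumption of genericity, irreducibility or non-resonance. We first consider any meromorphic connection on $\IP^1$ that has an irregular pole with regular semisimple leading term. We prove that some isomonodromy deformation of it lives on the trivial bundle if and only if the connection is semistable of degree zero (Theorem \ref{th:solv}). It follows that semisimple flat F-manifolds are in bijection with stable framed monodromy data (Theorem \ref{th:flat}). In the Frobenius case semistability is automatic, so \emph{Dubrovin's Riemann--Hilbert problem is solvable outside a hypersurface for all admissible monodromy data} (Theorem \ref{th:frob}). This completes the classification of semisimple Frobenius manifolds by their monodromy.

We then prove three sharper results in the Frobenius case. At a point where the problem has partial indices $k_1,\dots,k_n$, the tau function vanishes to order exactly $\frac12\sum k_a^2$ (Theorem \ref{th:mult}). The map $\nu(u):{\rm so}_n\to U_+$ is surjective for every $u$ (Theorem \ref{th:onto}). Finally, a matrix $S\in U_+$ is the Stokes matrix of a Frobenius manifold if and only if it is not a direct sum of two blocks on which $S^{-1}S^T$ has disjoint spectra (Theorem \ref{th:which}).

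Our main argument is a several-component relative of the result of Segal and Wilson \cite[Section 8]{SW} that the first KP flow carries every point of index zero of their Grassmannian into the big cell. The multiplicity formula is modelled on the Riemann--Kempf singularity theorem \cite{Kem} and on the Schur expansion of tau functions \cite{SW}. The relation between multi-component KP and WDVV is described by van de Leur \cite{vdL}. The proof of surjectivity uses Bolibruch's idea of spreading the exponents far apart. All our results concern the classical moduli spaces. The question in \cite{Xu} of an intrinsic geometry for their quantization is not treated here.

\vspace{3mm}
Section \ref{sec:pre} recalls Dubrovin connections, isomonodromy deformations and monodromy data. Section \ref{sec:stab} proves the solvability criterion and classifies flat F-manifolds. Section \ref{sec:frob} contains the results on Frobenius manifolds.

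\section{Preliminaries on Frobenius manifolds and monodromy data}\label{sec:pre}
\subsection{Frobenius manifolds and flat F-manifolds}
\begin{defi}
A (homogeneous) \emph{flat F-manifold} is a complex manifold with a commutative associative product $\circ$ with unit $e$ on its tangent bundle, a connection $\hat\nabla$ and a vector field $E$. It is required that $\hat\nabla-z\circ$ be flat and torsion free for all $z\in\IC$, and that
\[\hat\nabla e=0,\qquad \hat\nabla\hat\nabla E=0,\qquad \mathcal L_E(\circ)=\circ .\]
A \emph{Frobenius manifold} of charge $d$ has in addition a non-degenerate symmetric form $g$ with $\hat\nabla g=0$, $g(X\circ Y,Z)=g(X,Y\circ Z)$ and $\mathcal L_Eg=(2-d)g$.
\end{defi}
The manifold is \emph{semisimple} if its generic tangent algebra is $\IC^n$. Near a generic point the eigenvalues $u_1,\dots,u_n$ of $E\circ$ are then distinct and form \emph{canonical coordinates}, in which $\partial_i\circ\partial_j=\delta_{ij}\partial_i$ and $E=\sum u_i\partial_i$. We view $u$ as a point of the set $\hreg$ of diagonal matrices with distinct entries.

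\subsection{Dubrovin connections}
For a matrix function $V(u)$ put $V_j={\rm ad}_u^{-1}{\rm ad}_{E_{jj}}V$, taken with zero diagonal, where $E_{jj}$ is the elementary matrix. The system
\begin{equation}\label{eq:dub}
\partial_zF=\Big(u+\frac Vz\Big)F,\qquad \partial_jF=(zE_{jj}+V_j)F
\end{equation}
is compatible if and only if $V$ satisfies the isomonodromy equation
\begin{equation}\label{eq:iso}
\partial_jV=[V_j,V],\qquad j=1,\dots,n.
\end{equation}

\begin{pro}[{\cite[Lecture 3]{Du1}, \cite[Chapter VII]{Sab}, \cite{Co2}}]\label{pr:dict}
Let $\cC\subset\hreg$ be a ball. Consider the pairs $(V,\psi)$ on $\cC$, where $V$ solves \eqref{eq:iso} and $\psi$ is a vector with nowhere vanishing components and $\partial_j\psi=V_j\psi$. A constant invertible diagonal matrix $c$ acts by $(V,\psi)\mapsto(cVc^{-1},c\psi)$.
\begin{enumerate}
\item Flat F-manifold structures on $\cC$ with canonical coordinates $u$ are in bijection with the pairs such that $V\psi=0$, modulo all $c$.
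\item Frobenius structures of charge $d$ on $\cC$ with canonical coordinates $u$ are in bijection with the pairs such that $V^T=-V$ and $V\psi=-\frac d2\psi$, modulo the $c$ with $c^2=1$.
\end{enumerate}
The tangent bundle is identified with $\IC^n$ by $\partial_j\mapsto E_{jj}\psi$. Then $\hat\nabla_j=\partial_j-V_j$, the operator $V+\hat\nabla E$ is scalar, and $g$ is the standard form.
\end{pro}

\subsection{Isomonodromy deformations}\label{sec:family}
Let $X$ be a compact connected Riemann surface and let $1/z$ be a local coordinate at a point $p$. Consider a holomorphic bundle of rank $n$ on $X$ with a meromorphic connection $\nabla$. Assume that near $p$ the connection matrix is $(A_r+O(1/z))z^{r-1}dz$, where $r\ge1$ and $A_r$ has distinct eigenvalues. The other poles are arbitrary.

The completed stalk at $p$ has a basis $\eps_1,\dots,\eps_n$ over $\IC[[1/z]]$ such that the expressions
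\begin{equation}\label{eq:formal}
z^{\lambda_j}e^{q_j(z)+u_jz}\,\eps_j,\qquad q_j\in z^2\IC[z],
\end{equation}
are formally flat. We fix such a basis. A punctured neighbourhood of $p$ is covered by $2r$ sectors of opening slightly greater than $\pi/r$. In each of them there is, for each $j$, a unique flat section asymptotic to \eqref{eq:formal}. These sections are the \emph{canonical solutions}.

We will move only the coefficients $u_j$, starting from their given value $u^0$. Let $B=\IC^n$ if $r\ge2$, and let $B$ be the universal cover of $\hreg$, based at $u^0$, if $r=1$.

\begin{thm}[\cite{JMU, Mal}, see also {\cite{Pal} and \cite[Chapter III]{Sab}}]\label{th:mal}
The bundle, the connection and the basis $\eps$ extend to a bundle $\cE$ on $X\times B$, a flat meromorphic connection $\nabla$, and a basis $\eps$ of the completion of $\cE$ along $p\times B$, such that
\begin{itemize}
\item[\rm(a)] the operators $\nabla_i=\nabla_{\partial/\partial u_i}$ have no poles outside $p\times B$;
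\item[\rm(b)] the expressions \eqref{eq:formal}, with $q_j$ and $\lambda_j$ independent of $u$, are formally flat in all directions.
\end{itemize}
The extension is unique, also over any simply connected domain in $B$ containing $u^0$. Locally on $B$ the sectors can be kept fixed, and the canonical solutions are flat in all directions.
\end{thm}
The construction takes place on a disc around $p$. Outside this disc one uses the pull-back of the given connection, so the genus and the other poles play no role. We write $\cE_u$ for the restriction of $\cE$ to $X\times u$. If a section has the formal expansion $s=\sum s_j\eps_j$, then (b) says that
\begin{equation}\label{eq:nabla}
(\nabla_is)_j=\partial_is_j-\delta_{ij}\,z\,s_j .
\end{equation}

\subsection{Monodromy data}\label{sec:data}
Now let $X=\IP^1$, $p=\infty$ and $r=1$, and let the only other pole be a simple pole at $0$. After rotating $z$ and renumbering, any $u^0\in\hreg$ with any admissible choice of sectors takes the following form. We have ${\rm Re}\,u^0_1<\dots<{\rm Re}\,u^0_n$, and the sectors are slight enlargements of $0\le\pm\arg z\le\pi$. The two bases $F_\pm$ of canonical solutions, continued to the universal cover of $\IC^*$, satisfy
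\begin{equation}\label{eq:stokes}
F_+(z)=F_-(z)S_+,\qquad F_+(ze^{2\pi\ii})=F_-(z)S_-e^{2\pi\ii\Lambda},
\end{equation}
where $\Lambda={\rm diag}(\lambda_j)$. The Stokes matrices $S_+$ and $S_-$ are upper and lower triangular unipotent. The monodromy of $F_+$ is $\sM=S_+^{-1}S_-e^{2\pi\ii\Lambda}$. Let $\Phi(z)$ be the matrix of $F_+$ in a holomorphic trivialization of the bundle over $\IC$.

\begin{defi}
A \emph{monodromy datum} is a tuple $(\Lambda,S_+,S_-,\Phi)$. Here $\Lambda$ is diagonal, $S_+$ and $S_-$ are upper and lower triangular unipotent, and $\Phi$ is a holomorphic ${\rm GL}_n$-valued function on the universal cover of $\IC^*$ such that
\[\Phi(ze^{2\pi\ii})=\Phi(z)\sM,\qquad A(z):=z\Phi'(z)\Phi(z)^{-1}\ \text{ is holomorphic at }0 .\]
A \emph{framing} is an eigenvector $\se\neq 0$ of $A(0)$. We identify $(\Phi,\se)$ with $(\gamma\Phi,\gamma(0)\se)$ for holomorphic $\gamma:\IC\to{\rm GL}_n$. An invertible diagonal matrix $c$ acts by $(S_\pm,\Phi)\mapsto(cS_\pm c^{-1},\Phi c^{-1})$.
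\end{defi}
By the theorem of Birkhoff, Malgrange and Sibuya \cite[Chapter II]{Sab}, every triple $(\Lambda,S_+,S_-)$ comes from a unique germ at $\infty$ of a connection with basis $\eps$ and leading term $u^0$. The function $\Phi$ extends this germ to $\IP^1$. Thus monodromy data are the same as connections of the above type, and each datum has its family $\cE$ on $\IP^1\times B$.

\begin{defi}
A datum is \emph{self-dual} if $\Lambda=0$, $S_+=S_-^T=:S$, and
\[\eta(z):=\Phi(ze^{\pi\ii})^{-T}\,S\,\Phi(z)^{-1}\]
is holomorphic and invertible at $0$.
\end{defi}

\begin{rmk}
Dubrovin's admissible data \cite{Du2, CDG} are tuples $(\eta,\mu,R,S,C)$. The matrix $\eta$ is symmetric and invertible, $\mu$ is diagonal with $\mu\eta+\eta\mu=0$, and $R=\sum_{k\ge1}R_k$ with $[\mu,R_k]=kR_k$ and $R_k^T\eta=(-1)^{k+1}\eta R_k$. They are subject to
\[CS^TS^{-1}C^{-1}=e^{2\pi\ii\mu}e^{2\pi\ii R},\qquad S=C^{-1}e^{-\pi\ii R}e^{-\pi\ii\mu}\eta^{-1}C^{-T}.\]
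Such a tuple gives a self-dual datum with $\Phi=z^\mu z^RCS$, $A(0)=\mu$ and $\eta(z)=\eta$. Our definition also allows $A(0)$ to be non-diagonalizable.
\end{rmk}

\subsection{The Riemann--Hilbert--Birkhoff problem}\label{sec:rhb}
The \emph{Riemann--Hilbert--Birkhoff (RHB) problem} of a datum is \emph{solvable at} $u\in B$ if $\cE_u$ is a trivial bundle. For $u$ near $u^0$ this is the classical problem. It asks for matrices $F_\pm=(1+O(1/z))z^\Lambda e^{zu}$ in the two sectors that satisfy \eqref{eq:stokes}, with $F_+\Phi^{-1}$ holomorphic and invertible on $\IC$.

\begin{pro}\label{pr:rhb}
On the open set where its RHB problem is solvable, a framed datum gives a solution $V$ of \eqref{eq:iso} and an eigenvector $\psi$ of $V$ with $\partial_j\psi=V_j\psi$. The pair $(V,\psi)$ is conjugate to $(A(0),\se)$. Every pair with these properties on a ball in $B$ comes from a unique framed datum.
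\end{pro}
\begin{proof}
Use the global frame of $\cE_u$ that equals $\eps$ at $\infty$. Coordinates in this frame are obtained from coordinates in $\eps$ by a formal matrix $H=1+H_1/z+\cdots$. By (a), (b) and Liouville's theorem, the connection in this frame is \eqref{eq:dub} with
\begin{equation}\label{eq:V}
V=\Lambda+[H_1,u].
\end{equation}
The fibre at $z=0$ is a flat bundle over $B$, and $\psi$ is the flat section through $\se$.

Conversely, for a solution $V$ on a ball, the system \eqref{eq:dub} satisfies (a) and (b), see \cite{JMU}. Theorem \ref{th:mal}, applied with an initial point in the ball, extends it uniquely to $B$. Its fibre at $u^0$ is the datum.
\end{proof}

Suppose that $\cE_u$ has degree zero, and let $\pi:\IP^1\times B\to B$ be the projection. Locally on $B$ and for large $m$, the cohomology of $\cE_u(-\infty)$ is computed by the map
\begin{equation}\label{eq:tau}
\pi_*\cE(m\infty)\longrightarrow\pi_*\big(\cE(m\infty)/\cE(-\infty)\big)
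\end{equation}
between two bundles of rank $n(m+1)$. Let $\tau$ be its determinant, which is defined up to a unit. The zero locus $\Theta$ of $\tau$ is the set where $\cE_u$ is not trivial. So either $\Theta=B$, or $\Theta$ is a divisor. In the second case it is the divisor of the Jimbo--Miwa--Ueno tau function \cite{Pal}. The definition of $\tau$ applies to every family of degree zero on $\IP^1$ from Section \ref{sec:family}. Our problem is to decide when $\tau\not\equiv0$.

\section{Isomonodromy deformation and stability}\label{sec:stab}
In Section \ref{sec:sub} we describe the subconnections of an isomonodromic family. In Section \ref{sec:sec} we show that they account for all holomorphic sections at a generic point. Section \ref{sec:solv} deduces the solvability criterion, and Section \ref{sec:flat} applies it to flat F-manifolds. In the first three subsections, $\cE$ is any family as in Theorem \ref{th:mal}.

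\subsection{Subconnections}\label{sec:sub}
A \emph{subconnection} of $\cE_u$ is a subbundle preserved by the connection away from its poles.

\begin{lem}\label{le:sub}
The completed stalk at $p$ of a subconnection is $\bigoplus_{j\in I}\IC[[1/z]]\eps_j$ for a subset $I\subset\{1,\dots,n\}$. This subset determines the subconnection, which we denote by $\cE_{u,I}$. The subsets that occur, and the degrees of the bundles $\cE_{u,I}$, do not depend on $u$.
\end{lem}
\begin{proof}
The formal connections $\IC((1/z))\eps_j$ are simple and pairwise non-isomorphic, so every submodule of their sum is a partial sum. Since a subbundle is saturated, this gives the first claim. The subconnection has its own canonical solutions in the same sectors. By uniqueness, they are the canonical solutions of $\cE_u$ with indices in $I$. Hence $I$ determines the subconnection.

Take a ball in $B$ over which the sectors are fixed, and two points $u,u'$ in it. By (a), parallel transport along the ball identifies the connections $\cE_u$ and $\cE_{u'}$ over $X\setminus p$, and it matches their canonical solutions. So the image of $\cE_{u,I}$ is spanned, in each sector, by the canonical solutions with indices in $I$. Its fibres converge at $p$ to the span of the $\eps_j(p)$ with $j\in I$. By the removable singularity theorem it extends to a subbundle, which is $\cE_{u',I}$.

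The degree of a bundle with connection is minus the sum of the traces of the residues. At $p$ the trace depends only on the $\lambda_j$ with $j\in I$. At the other poles it is preserved by parallel transport.
\end{proof}
We call these subsets \emph{invariant} and put $\deg I=\deg\cE_{u,I}$. The empty set and the full set are invariant.

\subsection{Holomorphic sections at a generic point}\label{sec:sec}
\begin{thm}\label{th:h0}
For all $u$ outside a proper analytic subset of $B$,
\[\dim H^0(X,\cE_u)=\max_I\ \chi(X,\cE_{u,I}),\]
where $I$ runs over the invariant subsets.
\end{thm}
\begin{proof}
The right side is independent of $u$ by Lemma \ref{le:sub} and Riemann--Roch. The inequality $\ge$ holds for all $u$, because $H^0(\cE_{u,I})\subset H^0(\cE_u)$.

Let $h$ be the minimum of $\dim H^0(\cE_u)$. By Grauert's theorems, it is attained outside a proper analytic subset. Moreover, over a ball $\cC$ in the complement, every section of $\cE_u$ is the restriction of an element of $\cN=H^0(X\times\cC,\cE)$. Each $s\in\cN$ has formal components $s_j\in\cO(\cC)[[1/z]]$. Put
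\[I=\{i:\ s_i\neq0\text{ for some }s\in\cN\}.\]

For $i\in I$, choose $s^{(i)}\in\cN$ whose $i$-th component has the least possible order $m$ in $1/z$. We claim that $m=0$. If $m>0$, then $\nabla_is^{(i)}$ has no pole along $p\times\cC$ by \eqref{eq:nabla}, and it has no other pole by (a). So it lies in $\cN$. By \eqref{eq:nabla} its $i$-th component has order $m-1$, a contradiction. Thus the constant term $c_i\in\cO(\cC)$ of $s^{(i)}_i$ is nonzero. Fix $u\in\cC$ with $c_i(u)\ne0$ for all $i\in I$.

Consider the meromorphic sections of $\cE_u$ whose formal components outside $I$ vanish. They form a vector space over the function field of $X$. This space is preserved by covariant differentiation, which is diagonal in the basis $\eps$. So it is the space of meromorphic sections of a subconnection $\cE_{u,I'}$ with $I'\subset I$. It contains the restrictions of all elements of $\cN$. Hence $I'=I$ and
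\[H^0(\cE_{u,I})=H^0(\cE_u).\]

For $i\in I$ and $k\ge1$, restrict $\nabla_i^ks^{(i)}$ to $X\times u$. By (a) and \eqref{eq:nabla}, this is a section of $\cE_{u,I}$ whose only pole is at $p$, and its polar part is
\[\big((-1)^kc_i(u)z^k+\text{lower powers of }z\big)\,\eps_i .\]
These polar parts span all polar parts of $\cE_{u,I}$ at $p$. Therefore $H^1(\cE_{u,I})\to H^1(\cE_{u,I}(kp))$ is injective for every $k$. The target vanishes for large $k$, so $H^1(\cE_{u,I})=0$ and $h=\chi(\cE_{u,I})$.
\end{proof}

\subsection{The solvability criterion}\label{sec:solv}
\begin{defi}
The family $\cE$, or its monodromy datum, is \emph{semistable} if $\deg\{1,\dots,n\}=0$ and $\deg I\le0$ for every invariant subset $I$.
\end{defi}

\begin{thm}\label{th:solv}
Let $X=\IP^1$. The following are equivalent:
\begin{enumerate}
\item $\cE_u$ is trivial for some $u\in B$;
\item $\cE_u$ is trivial for all $u$ outside a divisor $\Theta\subset B$, which may be empty;
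\item $\cE$ is semistable.
\end{enumerate}
\end{thm}
\begin{proof}
The first two statements are equivalent by Section \ref{sec:rhb}. They imply the third, since a trivial bundle has no subbundle of positive degree.

Assume the third. The twist $\cE(-p)$, with the basis $\eps_j/z$, is again a family as in Theorem \ref{th:mal}, and $\chi(\cE_{u,I}(-p))=\deg I$. Theorem \ref{th:h0} gives $H^0(\cE_u(-p))=0$ for generic $u$. A bundle of degree zero on $\IP^1$ with this property is trivial.
\end{proof}

In particular, monodromy data in the sense of Jimbo--Miwa--Ueno \cite{JMU}, with at least one irregular pole, belong to a solution of their deformation equations if and only if they are semistable.

\begin{rmk}
The irregular pole cannot be dispensed with. Take a logarithmic connection of rank two and degree one on $\IP^1$ with Zariski dense monodromy. Tensor its symmetric square with a logarithmic connection on $\cO(-1)$. The result is irreducible and has degree zero. However the poles are moved, its bundle is $\cO(m)\oplus\cO\oplus\cO(-m)$ with $m$ odd.
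\end{rmk}

\subsection{Moduli space of flat F-manifolds}\label{sec:flat}
We return to the data of Section \ref{sec:data}, for which semistability is an explicit condition. Let $\IC^I$ be a coordinate subspace, and put $\lambda_I=\sum_{j\in I}\lambda_j$ and $u_I=\sum_{j\in I}u_j$. Let $\Phi_I$ be the exterior product of the columns of $\Phi$ with indices in $I$.

\begin{lem}
A subset $I$ is invariant if and only if $S_+$ and $S_-$ preserve $\IC^I$. In that case
\[\deg I={\rm ord}_{z=0}\big(z^{-\lambda_I}\Phi_I(z)\big),\]
and the fibre of $\cE_{u^0,I}$ at $0$ is $K_I=\lim_{z\to0}\Phi(z)\IC^I$.
\end{lem}
\begin{proof}
The condition is necessary by the proof of Lemma \ref{le:sub}. If it holds, the solutions $F_\pm\IC^I$ span a flat subbundle over $\IC^*$, which extends to $\infty$ as in that proof. The section $z^{-\lambda_I}e^{-zu^0_I}\Phi_I$ of its determinant is single valued, and it is holomorphic and nonzero on $\IP^1\setminus0$. It has moderate growth at $0$, so it is meromorphic there. Hence the subbundle extends to $0$, with the stated degree and fibre.
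\end{proof}

\begin{defi}
A framed datum is \emph{stable} if it is semistable, and $\deg I<0$ for every invariant subset $I\ne\{1,\dots,n\}$ with $\se\in K_I$.

A \emph{marked} flat F-manifold or Frobenius manifold is such a structure on the complement of a proper analytic subset of $B$, with canonical coordinates $u$. Two of them are identified if they agree where both are defined.
\end{defi}

\begin{thm}\label{th:flat}
Marked flat F-manifolds are in bijection with the stable framed data such that $A(0)\se=0$, modulo diagonal matrices. Near a generic point, every semisimple flat F-manifold is isomorphic to an open part of a marked one.
\end{thm}
\begin{proof}
By Theorem \ref{th:solv}, a framed datum gives a pair $(V,\psi)$ on a non-empty open set exactly when it is semistable. The pair is then defined on the connected set $B\setminus\Theta$. In view of Propositions \ref{pr:dict} and \ref{pr:rhb}, it remains to show that a semistable framed datum is stable if and only if no component of $\psi$ vanishes identically.

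Let $I=\{j:\psi_j\not\equiv0\}$. For $i\notin I$ and $j\in I$ we have
\[0=\partial_j\psi_i=\frac{V_{ij}}{u_j-u_i}\,\psi_j ,\]
so $V_{ij}=0$. Thus the constant subbundle with fibre $\IC^I$ is a subconnection of \eqref{eq:dub}. It has degree zero, and its fibre at $0$ contains $\psi$. So $I$ is invariant, $\deg I=0$ and $\se\in K_I$. If the datum is stable, $I$ must be the full set.

Conversely, let $I$ be a proper invariant subset with $\deg I=0$ and $\se\in K_I$. A subbundle of degree zero of a trivial bundle is constant, and the fibre of $\cE_{u,I}$ at $\infty$ is $\IC^I$. Hence $\psi$ takes values in $\IC^I$.
\end{proof}

\begin{ex}\label{ex:gant}
If $S_+$ and $S_-$ preserve no common coordinate subspace other than $0$ and $\IC^n$, then stability is the single condition ${\rm tr}\,A(0)={\rm tr}\,\Lambda$.

At the other extreme, take $n=2$, $\Lambda={\rm diag}(0,1)$, $S_+\ne1$ and $S_-=1$. Then $\sM$ is a Jordan block, so the eigenvalues $\mu_1\ge\mu_2$ of $A(0)$ are integers, and the single valued solution has order $\mu_1$ at $0$. Degree zero means $\mu_1+\mu_2=1$, and then $\deg\{1\}=\mu_1>0$. So these Stokes data do not occur for any $u$ and $V$. This is the classical example of Gantmacher and Masani, see \cite{Bol}.
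\end{ex}

\section{Moduli space of Frobenius manifolds}\label{sec:frob}
In Section \ref{sec:sd} we show that self-dual data are semistable, which gives the classification of Frobenius manifolds. Section \ref{sec:mult} computes the multiplicities of $\Theta$. In Sections \ref{sec:construct}--\ref{sec:which} we forget the data at $z=0$ and determine which Stokes matrices occur.

\subsection{Self-dual data}\label{sec:sd}
Let $\iota(z)=-z$. A \emph{pairing} on $\cE$ is a flat non-degenerate form $P:\iota^*\cE\otimes\cE\to\cO$ with $P(\eps_i,\eps_j)=\delta_{ij}$.

\begin{lem}\label{le:pair}
A datum is self-dual if and only if its family has a pairing. If the RHB problem is solvable somewhere, this is equivalent to $V^T=-V$.
\end{lem}
\begin{proof}
A pairing is an isomorphism $\cE\cong\iota^*\cE^\vee$ of families with formal bases. By the uniqueness in Theorem \ref{th:mal}, it exists as soon as it exists at one point of $B$. So we may work at $u^0$.

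Suppose that $P$ exists. Flatness gives $\Lambda=0$. The two matrices
\begin{equation}\label{eq:gram}
P\big(F_+(ze^{\pi\ii}),F_-(z)\big),\qquad P\big(F_-(ze^{-\pi\ii}),F_+(z)\big)
\end{equation}
are constant, and their conjugates by $e^{zu}$ tend to $1$ in a sector of opening greater than $\pi$. So both equal $1$. By \eqref{eq:stokes} we get $P(F_+(ze^{\pi\ii}),F_+(z))=S_+=S_-^T$. The matrix of $P$ in the trivialization over $\IC$ is $\eta(z)$, so the datum is self-dual.

Conversely, for a self-dual datum define $P$ over $\IC$ by the matrix $\eta(z)$. It is flat, and both matrices \eqref{eq:gram} equal $1$. The frames $F_\pm e^{-zu}$ are asymptotic to $\eps$, so $P$ extends to $\infty$ with $P(\eps_i,\eps_j)=\delta_{ij}$.

On a trivial bundle, a pairing must be the standard form in the global frame. This form is flat exactly when $V$ is skew-symmetric, and flatness then forces $P(\eps_i,\eps_j)=\delta_{ij}$.
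\end{proof}

For a self-dual datum, $I$ is invariant exactly when $S$ is block diagonal with respect to $I$ and its complement $J$. Let $\pi_I$ be the coordinate projector onto $\IC^I$.

\begin{pro}\label{pr:sd}
A self-dual datum is semistable. An invariant subset $I$ has degree zero if and only if $\Phi\pi_I\Phi^{-1}$ is holomorphic at $0$.
\end{pro}
\begin{proof}
Since $\cE_u\cong\iota^*\cE_u^\vee$, the total degree is zero. The pairing gives a map $\cE_{u,I}\to\iota^*\cE_{u,I}^\vee$, which is invertible at $\infty$. Its determinant is a nonzero section of a line bundle of degree $-2\deg I$. So $\deg I\le0$, with equality if and only if $P$ is everywhere non-degenerate on $\cE_{u,I}$. The orthogonal of $\cE_{u,I}$ is $\cE_{u,J}$. Hence equality means that $\cE_u=\cE_{u,I}\oplus\cE_{u,J}$. This decomposition always holds away from $0$, and at $u^0$ its first projector is $\Phi\pi_I\Phi^{-1}$.
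\end{proof}

Thus a framed self-dual datum is stable unless it is an orthogonal direct sum of two nonzero data with $\se$ in one of the summands. We call $S$ \emph{indecomposable} if it is not block diagonal for any partition of $\{1,\dots,n\}$ into two non-empty subsets.

\begin{thm}\label{th:frob}
The RHB problem of every self-dual datum is solvable outside a divisor $\Theta\subset B$. Marked Frobenius manifolds of charge $d$ are in bijection with the stable framed self-dual data such that $A(0)\se=-\frac d2\se$, modulo diagonal matrices of signs.

In particular, let $(\eta,\mu,R,S,C)$ be any admissible tuple with $S$ indecomposable, and let $\se$ be any eigenvector of $\mu$. Then these are the monodromy data and the unit of a semisimple Frobenius manifold.
\end{thm}
\begin{proof}
The first claim follows from Proposition \ref{pr:sd} and Theorem \ref{th:solv}. By the proof of Theorem \ref{th:flat}, stability means that no component of $\psi$ vanishes identically. The bijection now follows from Propositions \ref{pr:dict} and \ref{pr:rhb} and Lemma \ref{le:pair}. If $S$ is indecomposable, the only invariant subsets are the empty set and the full set, so every framing is stable.
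\end{proof}

\subsection{Zeros of the tau function}\label{sec:mult}
Fix a self-dual datum and a point $u\in B$, and write
\[\cE_u\cong\cO(k_1)\oplus\dots\oplus\cO(k_n),\qquad k_1\ge\dots\ge k_n .\]
Self-duality gives $k_{n+1-a}=-k_a$.

\begin{lem}\label{le:gap}
If $k_1>0$, then each of the integers $0,1,\dots,k_1$ occurs among the $k_a$. In particular, $\dim H^0(\cE_u(-\infty))<n^2$.
\end{lem}
\begin{proof}
Let $1\le m\le k_1$, and let $\mathcal F$ be the sum of the summands with $k_a\ge m$. The connection induces an $\cO$-linear map from $\mathcal F$ to $(\cE_u/\mathcal F)\otimes\Omega^1([0]+2[\infty])\cong(\cE_u/\mathcal F)\otimes\cO(1)$. If no $k_a$ equals $m-1$, this map is zero. Then $\mathcal F$ is a subconnection of positive degree, contrary to Proposition \ref{pr:sd}. It follows that $k_1<n$, and the dimension in question is $\sum_{k_a>0}k_a<n^2$.
\end{proof}

Choose a meromorphic section $\sigma_a$ that generates the $a$-th summand over $\IC$. In the basis $\eps$ we have $\sigma_a=z^{-k_a}(v_a+O(1/z))$, where $v_1,\dots,v_n$ is a basis of $\IC^n$. Put $L^m={\rm span}\{v_a:k_a\ge m\}$. The function $P(\sigma_a,\sigma_b)$ is a polynomial in $z$, so $v_a^Tv_b=0$ whenever $k_a+k_b>0$. Counting dimensions, we obtain
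\begin{equation}\label{eq:perp}
(L^{m+1})^\perp=L^{-m}.
\end{equation}
For $t=(t_1,\dots,t_n)$ define
\begin{equation}\label{eq:Delta}
\Delta(t)=\det\left(\sum_{i=1}^nv_{a,i}\,v_{b,i}\,\frac{t_i^{\,j+l+1}}{j+l+1}\right)_{(b,l),\,(a,j)},\qquad 0\le j<k_a,\quad 0\le l<k_b .
\end{equation}
This is the Gram determinant of the basis $x^jv_a$ of $\bigoplus_{j\ge0}x^jL^{j+1}$, for the form $\sum_i\int_0^{t_i}f_i(x)g_i(x)\,dx$. So, up to a nonzero factor, it depends only on the filtration $L$. It is homogeneous of degree $\sum_{k_a>0}k_a^2$.

\begin{thm}\label{th:mult}
The lowest order term of $\tau(u+t)$ is a nonzero multiple of $\Delta(t)$. In particular,
\[{\rm mult}_u\,\Theta=\frac12\,(k_1^2+\dots+k_n^2).\]
\end{thm}
\begin{proof}
\emph{Step 1: $\Delta\neq0$.} This holds for any linearly independent vectors $v_a$, by induction on the number of positive $k_a$. Renumber the coordinates and rescale $v_1$ so that $v_{1,1}=1$. Subtract multiples of $v_1$ from the other vectors so that $v_{a,1}=0$ for $a>1$. This does not change the filtration.

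Now $t_1$ enters \eqref{eq:Delta} only through the summand $\big(t_1^{j+l+1}/(j+l+1)\big)$ of the block $a=b=1$. The determinant of this summand is $t_1^{k_1^2}$ times a Hilbert determinant, which is nonzero. Its smaller minors have smaller degree. Hence the coefficient of $t_1^{k_1^2}$ in $\Delta$ is a nonzero multiple of the determinant \eqref{eq:Delta} formed from $v_2,v_3,\dots$. So $\Delta\ne0$, and its degree in $t_1$ is exactly $k_1^2$.

\emph{Step 2: a presentation of the cohomology.} Let $\mathcal R=\IC[t]/(t_1,\dots,t_n)^\ell$ with $\ell>\deg\Delta$, and restrict $\cE$ to the corresponding infinitesimal neighbourhood of $u$. Let $Q$ be the first cohomology of $\cE(-\infty)$ over $\mathcal R$. It is the cokernel of \eqref{eq:tau} over $\mathcal R$, so its zeroth Fitting ideal is generated by $\tau(u+t)$. This ideal can be computed from any presentation of $Q$.

Let $\cW\subset\IC((1/z))^n$ consist of the expansions of the meromorphic sections of $\cE_u$ with no pole in $\IC$. Extend such a section $s$ by parallel transport in $t$. Its Taylor coefficients in $t$ are again meromorphic with no pole in $\IC$. By \eqref{eq:nabla} its expansion is $e^{zt}s$, where $t$ is viewed as a diagonal matrix. By induction on the order in $t$, these extensions generate over $\mathcal R$ all sections with poles only at $\infty$.

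Hence $Q$ is the cokernel of the map $s\mapsto[e^{zt}s]_+$ on $\cW\otimes\mathcal R$, where $[\ ]_+$ is the polynomial part in $z$. Composing with the automorphism $e^{-zt}$ of $\mathcal R[z]^n$, we see that $Q$ is the cokernel of
\[\Pi:\cW\otimes\mathcal R\longrightarrow\mathcal R[z]^n,\qquad \Pi(s)=e^{-zt}[e^{zt}s]_+ .\]
The same formula defines $\Pi$ on all of $\mathcal R((1/z))^n$. It fixes polynomials, and for $j\ge0$
\begin{equation}\label{eq:Pi}
\Pi(z^{-j-1}\eps_i)=\eps_i\int_0^{t_i}e^{-zx}\frac{x^j}{j!}\,dx .
\end{equation}
Indeed, both sides vanish at $t_i=0$ and have the same derivative in $t_i$.

\emph{Step 3: leading terms.} Give each $t_i$ weight $1$ and give $z$ weight $-1$. Then $\Pi$ preserves weights. The space $\cW$ has the basis
\[\sigma_{a,m}=z^{m+k_a}\sigma_a=z^mv_a+(\text{higher weight}),\qquad m\ge-k_a .\]
Write $\mathcal R[z]^n=Y_0\oplus Y_1$. Here $Y_0$ is spanned by the $z^lv_b$ with $0\le l<-k_b$, and $Y_1$ is spanned by the $z^mv_a$ with $m\ge\max(0,-k_a)$.

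For $m\ge\max(0,-k_a)$ we have $\Pi(\sigma_{a,m})=z^mv_a+(\text{higher weight})$. Since the weights in $\mathcal R[z]^n$ are bounded above, these elements form a basis of a complement of $Y_0$. The projection onto $Y_0$ along this complement differs from the projection along $Y_1$ by a map that strictly raises weights.

Therefore $Q$ is the quotient of $Y_0$ by the projections of the remaining elements $\Pi(\sigma_{a,-j-1})$, where $0\le j<k_a$. This is a presentation by a square matrix. By \eqref{eq:Pi}, its entry in row $(b,l)$ and column $(a,j)$ is
\[\frac{(-1)^l}{j!\,l!}\ v_b^*\Big(\sum_iv_{a,i}\frac{t_i^{\,j+l+1}}{j+l+1}\,\eps_i\Big)+(\text{terms of degree}>j+l+1),\]
where $(v_b^*)$ is the dual basis. For fixed $l$, the functionals $v_b^*$ with $k_b<-l$ form a basis of the annihilator of $L^{-l}$. By \eqref{eq:perp}, so do the functionals $v_b^T$ with $k_b>l$. After this constant change of rows, the determinant of the matrix is a nonzero multiple of $\Delta(t)$ plus terms of higher degree. It equals $\tau(u+t)$ up to a unit of $\mathcal R$, which proves the theorem.
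\end{proof}

\begin{cor}\label{co:red}
The divisor $\Theta$ is reduced. Its smooth points are exactly the points with splitting type $(1,0,\dots,0,-1)$. Every skew-symmetric solution of \eqref{eq:iso} has at most simple poles on $B$.
\end{cor}
\begin{proof}
At a generic point of a component of multiplicity $m$, the polynomial $\Delta$ is the $m$-th power of a linear form. So its degree in each variable is $0$ or $m$. By Step 1 we get $k_1^2=m=\sum_{k_a>0}k_a^2$, and thus $k_2\le0$. Lemma \ref{le:gap} gives $k_1=1$, so $m=1$. The smooth points are the points of multiplicity one, which gives the second claim.

The global frame in Proposition \ref{pr:rhb} is obtained by inverting \eqref{eq:tau}. By Cramer's rule $\tau H_1$ is holomorphic, and by \eqref{eq:V} so is $\tau V$.
\end{proof}

\begin{rmk}
The proof of Theorem \ref{th:mult} uses only (a), \eqref{eq:nabla} and the pairing, and not the connection in the $z$-direction. So it gives a second proof that $\tau\not\equiv0$. It also applies to the bundles with transition function $e^{zu}\gamma(z)$, where $\gamma$ is any analytic loop with $\gamma(-z)^T\gamma(z)=1$. Thus for every element $\gamma$ of Givental's twisted loop group \cite{Giv}, the loop $e^{zu}\gamma(z)$ has a Birkhoff factorization for generic $u$.
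\end{rmk}

\subsection{Self-dual data with a given Stokes matrix}\label{sec:construct}
Let $S\in U_+$, and take the Jordan decomposition $\sM=S^{-1}S^T=\sM_se^{2\pi\ii N}$. Since $\sM^TS\sM=S$, the matrices $\sM_s$ and $e^{xN}$, $x\in\IC$, preserve the form $S$. Put $\langle f,f'\rangle=f^TSe^{\pi\ii N}f'$. This form is non-degenerate, $\sM_s$ preserves it, $N$ is skew for it, and
\[\langle f',f\rangle=\langle f,\sM_sf'\rangle .\]
So it pairs the eigenspaces $W_\zeta$ and $W_{1/\zeta}$ of $\sM_s$. It is symmetric on $W_1$ and alternating on $W_{-1}$.

A \emph{system of flags} is a choice of an $N$-stable complete flag in each $W_\zeta$, such that the flags in $W_\zeta$ and $W_{1/\zeta}$ are annihilators of each other. For $\zeta\ne\pm1$, any $N$-stable flag in $W_\zeta$ may be used.

For $\zeta=\pm1$, any $N$-stable isotropic subspace $Z\subset W_\zeta$ is a member of such a flag. Indeed, if $Z^\perp/Z$ has dimension at least two, then it contains a nonzero isotropic vector killed by $N$. One takes a vector in the intersection of the kernel and the image of $N$, or any isotropic vector if $N$ acts by zero. So $Z$ can be enlarged step by step to a maximal isotropic subspace.

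Given a system of flags, choose a basis $f_1,\dots,f_n$ adapted to the flags, and an involution $a\mapsto\bar a$, such that $\langle f_a,f_b\rangle\ne0$ exactly when $b=\bar a$. The involution has at most one fixed point, namely the middle vector of $W_1$. Write $a\prec b$ if $f_a$ and $f_b$ lie in the same eigenspace and $f_a$ comes first in its flag. For any $\kappa\ge1$ we can choose numbers $\mu_a$ with
\begin{equation}\label{eq:mu}
\sM_sf_a=e^{2\pi\ii\mu_a}f_a,\qquad \mu_{\bar a}=-\mu_a,\qquad \mu_a-\mu_b\ge\kappa\ \text{ for }a\prec b .
\end{equation}
Define $\mu$ by $\mu f_a=\mu_af_a$.

\begin{lem}\label{le:construct}
The function $\Phi=z^\mu z^N$ defines a self-dual datum with Stokes matrix $S$ and $A(0)=\mu$. Its matrix $\eta$ is constant, and $f_a^T\eta f_b\ne0$ exactly when $b=\bar a$.
\end{lem}
\begin{proof}
The monodromy of $\Phi$ is $\sM$. We have $A(z)=\mu+z^\mu Nz^{-\mu}$, and by \eqref{eq:mu} the second term is a polynomial vanishing at $0$. Both $\mu$ and $N$ are skew for $\langle\ ,\ \rangle$, so $\Phi$ preserves this form. Since $f^TSf'=\langle e^{\pi\ii N}f,f'\rangle$, we get
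\[f^T\eta(z)f'=\big\langle\Phi(z)^{-1}e^{-\pi\ii\mu}f,\ \Phi(z)^{-1}f'\big\rangle=\langle e^{-\pi\ii\mu}f,f'\rangle .\qedhere\]
\end{proof}

\subsection{Surjectivity of the Riemann--Hilbert--Birkhoff map}\label{sec:onto}
So far we have fixed the whole datum and moved $u$. We now fix $u$ and $S$, and move the exponents $\mu_a$.

\begin{thm}\label{th:onto}
For every $u\in\hreg$ and every admissible choice of sectors, the map $\nu(u):{\rm so}_n\to U_+$ is surjective. Every $S\in U_+$ has a diagonalizable preimage.
\end{thm}
\begin{proof}
We may take $u$ as the base point $u^0$. Start from the datum of Lemma \ref{le:construct} with $\kappa=2n^2+1$. Let $\cN=H^0(\cE_u(-\infty))$. Its dimension is less than $n^2$ by Lemma \ref{le:gap}. Over $\IC$ we write sections as $s=\sum s^a(z)f_a$.

Suppose that $\cN\ne0$. Dividing by a power of $z$, we find $s\in\cN$ with $s(0)\ne0$. The function $P(s,s)$ is holomorphic on $\IP^1$ and vanishes at $\infty$. So it is zero, and $s(0)$ is isotropic for $\eta$. Hence $s^a(0)\neq0$ for some $a$ with $\bar a\ne a$.

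Replace $(\mu_a,\mu_{\bar a})$ by $(\mu_a-1,\mu_{\bar a}+1)$. Then \eqref{eq:mu} still holds with $\kappa$ lowered by two, and the bundle changes only at $0$. In the old coordinates, a section $\tilde s$ of the new bundle satisfies $\tilde s^a(0)=0$. Its component $\tilde s^{\bar a}$ may have a simple pole at $0$, and its other components are holomorphic.

Let $\tilde s$ be a global section of the new bundle that vanishes at $\infty$. The function $P(s,\tilde s)$ has at most one simple pole, and it has a double zero at $\infty$. So it is zero. Its residue at $0$ is a nonzero multiple of $s^a(0)\,{\rm Res}_0\,\tilde s^{\bar a}$, so $\tilde s$ has no pole. Therefore the new space $\cN$ is the hyperplane $\{\tilde s^a(0)=0\}$ in the old one.

After fewer than $n^2$ steps we reach a self-dual datum with $\cN=0$, and still $\kappa\ge1$. Its bundle $\cE_u$ is trivial. By Proposition \ref{pr:rhb} and Lemma \ref{le:pair}, its connection is $\partial_z-u-V/z$ with $V$ skew-symmetric and conjugate to $\mu$. Its Stokes matrix is $S$.
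\end{proof}

\subsection{Stokes matrices of Frobenius manifolds}\label{sec:which}
Besides $V$, a Frobenius manifold needs a unit. This is the only source of an obstruction.

\begin{thm}\label{th:which}
For $S\in U_+$ the following are equivalent:
\begin{enumerate}
\item $S$ is the Stokes matrix of a marked Frobenius manifold;
\item whenever $S=S_I\oplus S_J$ for a partition into non-empty subsets $I$ and $J$, the matrices $S_I^{-1}S_I^T$ and $S_J^{-1}S_J^T$ have a common eigenvalue.
\end{enumerate}
When these hold, the manifold can be chosen with $\hat\nabla E$ diagonalizable.
\end{thm}
\begin{proof}
Suppose that the second condition fails for $I$ and $J$, and take any framed self-dual datum with Stokes matrix $S$. Then $\pi_I$ is a polynomial in $\sM$. The matrix $\Phi\sM\Phi^{-1}$ is the value at $\theta=2\pi$ of the solution of
\[dY/d\theta=\ii A(ze^{\ii\theta})Y,\qquad Y(0)=1 .\]
So it is holomorphic at $z=0$, with value $e^{2\pi\ii A(0)}$. Hence $\Phi\pi_I\Phi^{-1}$ is holomorphic at $0$, and $\se$ is an eigenvector of its value there. This means that $\se\in K_I$ or $\se\in K_J$. By Proposition \ref{pr:sd} we have $\deg I=\deg J=0$. So the datum is not stable, and by Theorem \ref{th:frob} there is no Frobenius manifold.

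Now assume the second condition. Decompose $S$ into indecomposable blocks. This gives $N$-stable decompositions $W_\zeta=\bigoplus_\beta W_{\zeta,\beta}$, where $\beta$ runs over the blocks that have $\zeta$ as an eigenvalue. Different blocks are orthogonal, and the spectrum of each block is closed under inversion. Pick one $\zeta$ from each pair $\{\zeta,1/\zeta\}$. If $W_\zeta$ has at least two summands, we define an $N$-stable isotropic subspace $Z_\zeta\subset W_\zeta$ as follows.

For $\zeta\ne1$, choose nonzero vectors $w_\beta\in W_{\zeta,\beta}\cap\ker N$, and let $Z_\zeta$ be the line through $\sum w_\beta$.

For $\zeta=1$, choose $N$-stable isotropic subspaces $Z'_\beta\subset W_{1,\beta}$ such that $Z_\beta'^\perp/Z'_\beta$, formed in $W_{1,\beta}$, has dimension one or two. Then $N$ acts by zero on this quotient, since ${\rm so}_1$ and ${\rm so}_2$ contain no nonzero nilpotent matrix. Choose non-isotropic vectors $w_\beta\in Z_\beta'^\perp$. There are at least two of them, so we can scale them to have $\sum\langle w_\beta,w_\beta\rangle=0$. Let $Z_1$ be spanned by $\bigoplus Z'_\beta$ and $\sum w_\beta$.

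In both cases, $Z_\zeta$ contains $\sum w_\beta$ but no non-empty proper partial sum of the $w_\beta$. Choose a system of flags that contains all the $Z_\zeta$, and take the datum of Lemma \ref{le:construct}.

Suppose that $I$ is a non-empty proper invariant subset with $\deg I=0$. The projector $\pi_I$ commutes with $\sM_s$ and $N$. So $\Phi\pi_I\Phi^{-1}=z^\mu\pi_Iz^{-\mu}$, and this is holomorphic at $0$ by Proposition \ref{pr:sd}. By \eqref{eq:mu}, $\pi_I$ then preserves all the flags. By assumption, one of the chosen $\zeta$ is an eigenvalue on both $\IC^I$ and $\IC^J$. For this $\zeta$, the vector $\pi_I(\sum w_\beta)$ is a non-empty proper partial sum, so it is not in $Z_\zeta$. This is a contradiction.

Thus every framing is stable. Theorem \ref{th:frob} gives a Frobenius manifold, and $\hat\nabla E$ is diagonalizable because $A(0)=\mu$ is.
\end{proof}

\begin{ex}
Let $\Gamma$ be any indecomposable symmetric complex matrix with $2$ on the diagonal. By Theorem \ref{th:which}, there is a semisimple Frobenius manifold with $S+S^T=\Gamma$. When $\Gamma$ is invertible, Dubrovin \cite[Lecture 5]{Du2} showed that the monodromy of the periods around $u_1,\dots,u_n$ is given by the reflections in a basis with Gram matrix $\Gamma$. So the geometric representation of every irreducible Coxeter group with non-degenerate form, finite or not, arises from a Frobenius manifold in this way.
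\end{ex}

We end by comparing with the classical rows of the two diagrams in \cite[Section 4]{Xu}. Modulo diagonal matrices, our results give
\[
\begin{array}{ccccc}
\fbox{Marked Frobenius manifolds}&\overset{\text{Thm \ref{th:frob}}}{\cong}&\fbox{Stable framed self-dual data}&\longrightarrow&U_+\\[3mm]
\fbox{Marked flat F-manifolds}&\overset{\text{Thm \ref{th:flat}}}{\cong}&\fbox{Stable framed data with $A(0)\se=0$}&\longrightarrow&{\rm GL}_n^*
\end{array}
\]
The image of the upper arrow is described by Theorem \ref{th:which}. If the unit is forgotten, then by Theorem \ref{th:onto} the Dubrovin connections at any one point $u$ already fill the whole Dubrovin--Ugaglia Poisson space. By Example \ref{ex:gant}, the corresponding statement for the dual Poisson group is false.

\begin{thebibliography}{99}
\bibitem{ABLR} A. Arsie, A. Buryak, P. Lorenzoni and P. Rossi, \emph{Semisimple flat F-manifolds in higher genus}, Comm. Math. Phys. 397 (2023).
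\bibitem{BHH} I. Biswas, V. Heu and J. Hurtubise, \emph{Isomonodromic deformations of irregular connections and stability of bundles}, Comm. Anal. Geom. 29 (2021).
\bibitem{Boa} P. Boalch, \emph{Stokes matrices, Poisson Lie groups and Frobenius manifolds}, Invent. Math. 146 (2001).
\bibitem{Bol} A. Bolibruch, \emph{On analytic transformation to Birkhoff standard form}, Proc. Steklov Inst. Math. 203 (1994).
\bibitem{BMM} A. Bolibruch, S. Malek and C. Mitschi, \emph{On the generalized Riemann--Hilbert problem with irregular singularities}, Expo. Math. 24 (2006).
\bibitem{Co1} G. Cotti, \emph{Degenerate Riemann--Hilbert--Birkhoff problems, semisimplicity, and convergence of WDVV-potentials}, arXiv:2011.04498.
\bibitem{Co2} G. Cotti, \emph{Riemann--Hilbert--Birkhoff inverse problem for semisimple flat F-manifolds, and convergence of oriented associativity potentials}, arXiv:2105.06329.
\bibitem{CDG} G. Cotti, B. Dubrovin and D. Guzzetti, \emph{Local moduli of semisimple Frobenius coalescent structures}, SIGMA 16 (2020).
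\bibitem{Du1} B. Dubrovin, \emph{Geometry of 2D topological field theories}, Lecture Notes in Math. 1620, Springer (1996), arXiv:hep-th/9407018.
\bibitem{Du2} B. Dubrovin, \emph{Painlev\'e transcendents in two-dimensional topological field theory}, in: The Painlev\'e property, Springer (1999).
\bibitem{DM} B. Dubrovin and M. Mazzocco, \emph{Monodromy of certain Painlev\'e-VI transcendents and reflection groups}, Invent. Math. 141 (2000).
\bibitem{DZ} B. Dubrovin and Y. Zhang, \emph{Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov--Witten invariants}, arXiv:math/0108160.
\bibitem{Get} E. Getzler, \emph{The jet-space of a Frobenius manifold and higher-genus Gromov--Witten invariants}, in: Frobenius manifolds, Vieweg (2004).
\bibitem{Giv} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in: Frobenius manifolds, Vieweg (2004).
\bibitem{Guz} D. Guzzetti, \emph{Inverse problem for semisimple Frobenius manifolds, monodromy data and the Painlev\'e VI equation}, arXiv:math/0010235.
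\bibitem{Heu} V. Heu, \emph{Stability of rank 2 vector bundles along isomonodromic deformations}, Math. Ann. 344 (2009).
\bibitem{JMU} M. Jimbo, T. Miwa and K. Ueno, \emph{Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I}, Physica D 2 (1981).
\bibitem{Kem} G. Kempf, \emph{On the geometry of a theorem of Riemann}, Ann. of Math. 98 (1973).
\bibitem{LL} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).
\bibitem{vdL} J. van de Leur, \emph{Twisted ${\rm GL}_n$ loop group orbit and solutions of the WDVV equations}, Int. Math. Res. Not. (2001).
\bibitem{Mal} B. Malgrange, \emph{Sur les d\'eformations isomonodromiques I, II}, Progr. Math. 37, Birkh\"auser (1983).
\bibitem{Man} Yu. Manin, \emph{F-manifolds with flat structure and Dubrovin's duality}, Adv. Math. 198 (2005).
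\bibitem{Miw} T. Miwa, \emph{Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions}, Publ. RIMS 17 (1981).
\bibitem{Pal} J. Palmer, \emph{Zeros of the Jimbo, Miwa, Ueno tau function}, J. Math. Phys. 40 (1999).
\bibitem{Sab} C. Sabbah, \emph{Isomonodromic deformations and Frobenius manifolds}, Universitext, Springer (2007).
\bibitem{SW} G. Segal and G. Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IHES 61 (1985).
\bibitem{Shr} V. Shramchenko, \emph{Riemann--Hilbert problem associated to Frobenius manifold structures on Hurwitz spaces: irregular singularity}, arXiv:0707.0696.
\bibitem{TX} Q. Tang and X. Xu, \emph{The boundary condition for some isomonodromy equations}, arXiv:2402.07269.
\bibitem{Tel} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).
\bibitem{Ug} M. Ugaglia, \emph{On a Poisson structure on the space of Stokes matrices}, Int. Math. Res. Not. (1999).
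\bibitem{Xu} X. Xu, \emph{Frobenius manifolds and quantum groups}, arXiv:1801.00123.
\end{thebibliography}
\end{document}
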